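\documentclass[12pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\F{{\mathbb F}}
\newcommand\C{{\mathbb C}}
\newcommand\Alt{{\mathfrak A}}
\newcommand\Sym{{\mathfrak S}}
\newcommand\cH{{\mathcal H}}
\newcommand\cN{{\mathcal N}}
\newcommand\cB{{\mathcal B}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Epi}{Epi}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{Subgroups of the outer automorphism group\\ of a free profinite group}
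\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\widehat F_n$ be the free profinite group of finite rank $n\geq 2$. We prove that every second countable profinite group is isomorphic to a closed subgroup of $\Out(\widehat F_n)$. The embedding can be chosen to lift to $\Aut(\widehat F_n)$ and to be trivial on the maximal prosolvable quotient of $\widehat F_n$. In particular, $\Out(\widehat F_2)$ contains all finite groups and all countable residually finite groups. Thus virtual torsion freeness, realization of finite subgroups on graphs, the Tits alternative and the rigidity theorem for higher rank lattices, which hold for $\Out(F_n)$, all fail for $\Out(\widehat F_n)$.
\end{abstract}

\section{Introduction}
Let $F_n$ be a free group of finite rank $n\geq 2$ and let $F:=\widehat F_n$ be its profinite completion. The group $\Aut(F)$ of continuous automorphisms and its quotient $\Out(F)$ are second countable profinite groups. The problem studied in this paper is to determine their subgroups up to isomorphism.

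The subgroups of $\Out(F_n)$ are severely restricted. The kernel of $\Out(F_n)\to\mathrm{GL}_n(\Z)$ is torsion free \cite{BT}, every finite subgroup is realized by automorphisms of a graph \cite{Culler,Zim}, and the Tits alternative holds \cite{BFH}. Answering Question~17 of \cite{BV}, Bridson and Wade \cite{BW} proved that an irreducible lattice of higher rank has finite image in $\Out(F_n)$.

Torsion is equally well behaved in the pro-$p$ category. The automorphisms of a free pro-$p$ group which are trivial on its abelianization form a torsion free group (cf.\ \cite{Lub}), and finitely generated virtually free pro-$p$ groups are fundamental groups of finite graphs of finite $p$-groups \cite{HZ}.

Much less is known about $\Out(F)$. For $n=2$, it contains the absolute Galois group of $\Q$, by Belyi's theorem \cite{Belyi}. Bleher, Chinburg and Lubotzky \cite{BCL} obtained large linear \emph{quotients} of open subgroups of $\Aut(F)$ from the homology of finite coverings. As far as we know, it has remained open whether the finite subgroups of $\Out(F)$ have bounded order and whether the theorem of Bridson and Wade holds for $\Out(F)$, although we have not found these questions stated in print. We show that second countability is the only restriction:

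\begin{theorem}\label{main}
Let $n\geq 2$ and let $G$ be a second countable profinite group. There is a continuous action of $G$ on $\widehat F_n$ such that:
\begin{enumerate}
\item the homomorphism $G\to\Out(\widehat F_n)$ is injective;
\item $G$ acts trivially on the maximal prosolvable quotient of $\widehat F_n$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $n\geq 2$.
\begin{enumerate}
\item Every open subgroup of $\Aut(\widehat F_n)$ or $\Out(\widehat F_n)$ contains a copy of every finite group.
\item A countable group embeds in $\Out(\widehat F_n)$ if and only if it is residually finite. In particular, the groups $\mathrm{SL}_m(\Z)$ embed for all $m$, and so do some finitely generated infinite torsion groups.
\item For every finite group $G$, there is a group $\widehat F_n\rtimes G$ with no nontrivial finite normal subgroup. If $G$ does not embed in $\mathrm{GL}_n(\Z)$, it is not the profinite completion of a finitely generated virtually free group.
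\end{enumerate}
\end{corollary}

Theorem~\ref{main} follows by successive approximation from a statement about finite groups. For a finite group $Q$ and a prime $p$, we denote by $I_p(Q)$ the augmentation ideal of $\F_pQ$.

\begin{definition}
An action of a finite group $G$ on $F$ is \emph{framed} if, for every prime $p$ and every open characteristic subgroup $K$ of $F$, the left ideal $I_p(F/K)$ is generated by $n$ elements fixed by $G$.
\end{definition}

The trivial action is framed. Every framed action can be approximated by faithful ones:

\begin{theorem}\label{approx}
Let $\alpha$ be a framed action of a finite group $G$ on $F$ and $K$ an open characteristic subgroup of $F$. There is a framed action $\beta$ of $G$ on $F$ such that:
\begin{enumerate}
\item $\alpha$ and $\beta$ induce the same action on $F/K$;
\item $\beta$ embeds $G$ in $\Out(F/K')$, for some open characteristic subgroup $K'\leq K$;
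\item if $\alpha$ is trivial on the maximal prosolvable quotient of $F$, then so is $\beta$.
\end{enumerate}
\end{theorem}

Let us describe the proof. Every automorphism of a finite quotient of $F$ lifts to $F$, by a lemma of Gasch\"utz. The difficulty is to lift the relations of $G$. We first let $G$ permute freely some quotients of $F$ isomorphic to a large alternating group, and then lift this action through a characteristic series of $F$ (Section~\ref{tower}).

The modules and permutation representations met along the way are of two kinds. Those which do not see the alternating quotients are controlled by $\alpha$. On all the others, $G$ acts almost freely (Section~\ref{free}). This allows us to cross the abelian layers of the series, which are homology groups of finite coverings (Section~\ref{abelian}). To cross a nonabelian layer, its simple factors must be arranged exactly into $G$-orbits of suitable types. This is done in Section~\ref{nonabelian}, by means of a congruence for the number of generating tuples of an almost simple group, uniform in the group (Section~\ref{counting}).

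Several classical ideas are used. We treat relation modules through augmentation ideals, as in Gruenberg \cite{Gru}. We count generating tuples by Hall's M\"obius inversion \cite{Hall}, together with a contraction argument of the kind used by Kratzer and Th\'evenaz \cite{KT}. The idempotents of Section~\ref{free} are analogues of Rokhlin towers. The classification of finite simple groups enters through the facts (S1)--(S3) below.

\section{Finite approximations of an action}\label{tower}

\subsection{Conventions and standard facts}
Homomorphisms of profinite groups are continuous. A \emph{$G$-group} is a group on which $G$ acts by automorphisms. For an element $z$ of a $G$-module, with $G$ finite, we put $\Tr z:=\sum_{g\in G}g(z)$. We denote by $v_p$ the $p$-adic valuation and by $\Alt_d$ the alternating group. For a finite simple group $T$ and a profinite group $L$, we let $M_T(L)$ be the intersection of the kernels of all epimorphisms $L\to T$.

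By Gasch\"utz's lemma (\cite{Gas}; cf.\ \cite{RZ}), given an epimorphism of finite groups, the number of generating $r$-tuples lying over a generating $r$-tuple of the quotient is independent of the latter. Consequently, two epimorphisms from a free profinite group of finite rank onto the same finite group differ by an automorphism of the source.

We use the following consequences of the classification, where $S$ is a nonabelian finite simple group.
\begin{enumerate}
\item[(S1)] $S$ is generated by two elements. Hence $|\Out(S)|\leq|S|$, and $\dim H^1(S,V)\leq\dim V$ for every finite dimensional module $V$ with $V^S=0$.
\item[(S2)] $\Out(S)$ has a subnormal series with at most five factors, all cyclic (cf.\ \cite{GLS}). Hence its subgroups are solvable and generated by five elements.
\item[(S3)] Let $E$ be a finite group with a unique minimal normal subgroup $N$, which is nonabelian. If $r\geq 2$, at least half of the $|N|^r$ lifts of a generating $r$-tuple of $E/N$ generate $E$ (\cite{LM} and \cite{DL}).
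\end{enumerate}

\begin{definition}
Let $G$ be finite and $d\geq 7$. A finite $G$-group $W\neq 1$ is \emph{of type $d$} if all its simple quotients are isomorphic to $\Alt_d$ and $G$ permutes its maximal normal subgroups freely.
\end{definition}

Such a group is perfect, and its proper subgroups have index at least $d$. The property persists if we replace $G$ by a subgroup or $W$ by a nontrivial equivariant quotient.

\subsection{The tower}\label{setup}
Let $G$, $\alpha$ and $K$ be as in Theorem~\ref{approx}. Until Section~\ref{end}, the group $G$ acts on $F$ through $\alpha$. We fix $d\geq 7$ so large that:
\begin{enumerate}
\item[(D1)] $d>|F/K|$, and $F$ has at least $|G|^3$ normal subgroups with quotient $\Alt_d$ (cf.\ (S3));
\item[(D2)] $d\geq 4|G|$, and Proposition~\ref{rokhlin} below holds for $G$ with $\epsilon=1/(4|G|)$;
\item[(D3)] $m-21-\log_2m\geq\log_2|G|$ and $60^{m-1}\geq 2m|G|^2$, for all $m\geq d$.
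\end{enumerate}

Put $K_1:=K\cap M_{\Alt_d}(F)$. Choose a sequence $T_1,T_2,\ldots$ in which every finite simple group, abelian or not, occurs infinitely often, and put
\[K_{j+1}:=M_{T_j}(K_j),\qquad Q_j:=F/K_j.\]
The subgroups $K_j$ are open and characteristic. Their images in a finite quotient of $F$ eventually become trivial, so that $F=\varprojlim Q_j$.

The group $Q_1$ is the product of $F/K$ and of at least $|G|^3$ copies of $\Alt_d$, which are permuted by $\alpha$. Some orbit length occurs at least $|G|$ times. Hence there is an invariant set of exactly $|G|$ copies, and an $\alpha$-invariant decomposition
\[Q_1=\bar Q_1\times W_1,\qquad W_1\cong(\Alt_d)^G,\]
in which $F/K$ is a factor of $\bar Q_1$. Let $\beta_1$ be the action of $G$ on $Q_1$ which equals $\alpha$ on $\bar Q_1$ and permutes the coordinates of $W_1$ by translation. From now on, $W_1$ carries this action. The composition $\phi_1\colon F\to\bar Q_1\subset Q_1$ is equivariant for $\alpha$ and $\beta_1$.

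If two normal subgroups of a group map onto the perfect group $W_1$, then so does their commutator, and hence their intersection. We can therefore define $W_j$ to be the smallest normal subgroup of $Q_j$ which maps onto $W_1$. It is immediate that $W_{j+1}$ maps onto $W_j$.

\begin{lemma}\label{simplequot}
Every simple quotient of $W_j$ factors through $W_1$.
\end{lemma}

\begin{proof}
Otherwise, some maximal normal subgroup of $W_j$ maps onto $W_1$. So do its $Q_j$-conjugates and their intersection, against the minimality of $W_j$.
\end{proof}

\subsection{Framed structures}
Let $p$ be a prime. Since $\alpha$ is framed, compactness gives $G$-fixed generators $\eta_1,\ldots,\eta_n$ of the augmentation ideal of $\F_p[[F]]$. We fix them once and for all. This ideal is a free module of rank $n$, so the $\eta_i$ form a basis. The formula $f-1=\sum_iD_i(f)\eta_i$ then defines a continuous $G$-equivariant derivation
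\[D\colon F\to\F_p[[F]]^n.\]

\begin{definition}
A \emph{structure of level $j$} is a pair $(\beta,\phi)$, where $\beta$ is an action of $G$ on $Q_j$ lifting $\beta_1$ and $\phi\colon F\to Q_j$ is an equivariant homomorphism lifting $\phi_1$. It is \emph{$p$-framed} if there are $\zeta_1,\ldots,\zeta_n$ in the ideal $J:=\ker(\F_pQ_j\to\F_p[Q_j/W_j])$ such that the $G$-fixed elements
\begin{equation}\label{xi}
\xi_i:=\phi(\eta_i)+\Tr\zeta_i,\qquad i=1,\ldots,n,
\end{equation}
generate the left ideal $I_p(Q_j)$. It is \emph{framed} if it is $p$-framed for all $p$.
\end{definition}

By Lemma~\ref{simplequot}, a structure makes $W_j$ a $G$-group of type $d$. If the structure is $p$-framed for one prime $p$, reduction modulo $J$ shows that
\begin{equation}\label{supplement}
\phi(F)\,W_j=Q_j.
\end{equation}
We will prove that $(\beta_1,\phi_1)$ is framed and that every framed structure lifts to a framed structure of the next level.

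\section{Almost free actions}\label{free}
This section is independent of the tower.

\begin{proposition}\label{rokhlin}
Let $g_0\geq 1$ and $0<\epsilon\leq 1/2$. For $d$ large enough, the following hold for all groups $G$ of order at most $g_0$ and all $G$-groups $W$ of type $d$.
\begin{enumerate}
\item If $W\rtimes G$ acts on a set $\Omega$, with $|\Omega|>1$ and $W$ transitive, then at most $\epsilon|\Omega|$ points have a nontrivial stabilizer in $G$.
\item Let $k$ be an algebraically closed field and $\Lambda_W:=\prod_V\End(V)$, where $V$ runs over the nontrivial simple $kW$-modules. There is an idempotent $e\in\Lambda_W$ whose translates $g(e)$, for $g\in G$, are pairwise orthogonal, and such that $\Tr e$ has rank at least $(1-\epsilon)\dim V$ on every $V$.
\end{enumerate}
\end{proposition}

We call a quantity \emph{large} if it is bounded below by a function of $d$ and $g_0$ alone which tends to infinity with $d$.

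The dimension of a nontrivial representation of a group of type $d$ is large. Indeed, let $\ell\in\{2,3\}$ differ from the characteristic. A Sylow $\ell$-subgroup of the image is monomial over the algebraic closure, so its derived length is bounded in terms of the dimension. On the other hand, it maps onto a Sylow $\ell$-subgroup of $\Alt_d$, whose derived length is large.

The proof of the proposition is by induction on $|W|$ and rests on the following lemma.

\begin{lemma}\label{chief}
Assume that (i) and (ii) hold for groups of type $d$ of order less than $|W|$. Let $N$ be minimal among the nontrivial $G$-invariant normal subgroups of $W$, and suppose that $N$ is not central.
\begin{enumerate}
\item[(a)] If $N$ is an elementary abelian $\ell$-group, it has a free $\F_\ell G$-summand of large rank.
\item[(b)] If $N=\prod_{x\in X}S_x$, with $S_x$ nonabelian simple, there is a nonempty subset $B\subseteq X$ whose $G$-translates are pairwise disjoint, such that either $|B|$ is large or $S_x\cong\Alt_d$.
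\end{enumerate}
\end{lemma}

\begin{proof}
(a) The $W/N$-module $N$ is semisimple and has no trivial constituent, so its dimension is large. By (ii) for $W/N$, the module $N\otimes\bar\F_\ell$ has a free $G$-submodule of at least half its dimension. This is a direct summand, and the maximal rank of a free summand does not change under field extension.

(b) Suppose that $W$ acts trivially on $X$. Being perfect, it acts on each $S_x$ by inner automorphisms, by (S2). Thus $S_x\cong W/C_W(S_x)\cong\Alt_d$, and $G$ acts freely on $X$.

Otherwise, all $W$-orbits in $X$ have length at least $d$. Apply (i) to $W/N$ and to the stabilizer in $G$ of each orbit. At least half of the points of $X$ then lie in free $G$-orbits, and we take for $B$ a set of representatives of these orbits.
\end{proof}

\subsection{Permutation representations}
\begin{proof}[Proof of (i) of Proposition~\ref{rokhlin}]
By induction, we can assume that $W$ is faithful on $\Omega$. Let $N$ be a minimal nontrivial $G$-invariant normal subgroup. If $N$ is intransitive, we apply induction to the set of its orbits. So let $N$ be transitive. It is not central, for otherwise $W=N$ would be abelian. It suffices to bound the proportion of points fixed by an element $t\neq 1$ of $G$ by the inverse of a large quantity.

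If $N$ is abelian, it is regular, and $t$ has $0$ or $|C_N(t)|$ fixed points. We conclude by (a) of Lemma~\ref{chief}.

Otherwise, take $B$ as in (b) and put $A:=\prod_{x\in B}S_x$. The groups $A$ and $t(A)$ commute. On the unitary representation $\C\Omega$, consider the operator
\[T:=\frac1{|A|}\sum_{s\in A}s^{-1}\,t(s).\]
Since $s^{-1}t(s)\,t$ is conjugate to $t$, the number of fixed points of $t$ is the trace of $Tt$. By Schur orthogonality, on an irreducible representation $\theta\boxtimes\theta'$ of $A\times t(A)$, the operator $T$ is either zero or a flip divided by $\dim\theta$. Bounding the trace of $Tt$ by the trace norm of $T$, we get
\begin{equation}\label{fixity}
\frac{|\Omega^t|}{|\Omega|}\leq\sum_{\theta\in\Irr A}\frac{w_\theta}{\dim\theta},
\end{equation}
where $w_\theta|\Omega|$ is the dimension of the $\theta$-isotypic part of $\C\Omega$.

For $B'\subseteq B$, the group $\prod_{x\in B'}S_x$ is normal in $N$, so its orbits have a common length $l(B')$. Its invariants make up a proportion $1/l(B')$ of $\C\Omega$. It is faithful on each orbit, because its normal subgroups are normal in $N$. Hence $l(B')!\geq 60^{|B'|}$.

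If $S_x\cong\Alt_d$, we can take $|B|=1$. The trivial representation then has weight at most $1/d$ in (\ref{fixity}), and the others have large dimension. If $|B|$ is large, choose in $B$ disjoint subsets $B_1,\ldots,B_u$ of size $b$. Outside a set of total weight at most $\sum_i1/l(B_i)$, we have $\dim\theta\geq 2^u$. The right hand side of (\ref{fixity}) is therefore at most $2^{-u}+\sum_i1/l(B_i)$. Choosing first $u$ and then $b$ makes this as small as we wish.
\end{proof}

\subsection{Linear representations}
\begin{proof}[Proof of (ii) of Proposition~\ref{rokhlin}]
It suffices to treat one module $V$ in each $G$-orbit, with $G$ replaced by its stabilizer. Thus $G$ acts on $\End(V)$. We will decompose the identity into orthogonal idempotents of equal rank, permuted by $G$ so that all but a proportion $\epsilon$ of them lie in free orbits. The sum of one idempotent from each free orbit is then the required $e$.

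Let $\bar W\neq 1$ be the image of $W$ in $\mathrm{PGL}(V)$ and $N$ a minimal nontrivial $G$-invariant normal subgroup of $\bar W$. If $N$ were central, commutators with lifts of its elements would define characters of the perfect group $W$. These lifts would then be scalars, by Schur's lemma. So Lemma~\ref{chief} applies to $N$.

Let $\cB\subseteq\End(V)$ be the semisimple algebra spanned by the lifts of the elements of $N$. The group $W$ permutes its primitive central idempotents transitively. If there is more than one, we conclude by (i). So we assume that $\cB$ is a matrix algebra. Then $N$ acts on it faithfully.

Suppose that $N=\prod_xS_x$ is nonabelian. The subalgebras $\cB_x$ defined by the $S_x$ commute, since $S_x$ is perfect. They are semisimple with center $k$, and $\cB=\bigotimes_x\cB_x$. As $S_x$ is faithful on $\cB_x$, the matrix algebra $\bigotimes_{x\in B}\cB_x$ has large size $q$, in both cases of (b). Let $e_1,\ldots,e_q$ be its diagonal idempotents. The products $\prod_{g\in G}g(e_{i(g)})$, for $i\colon G\to\{1,\ldots,q\}$, decompose the identity. A nontrivial element of $G$ fixes a proportion at most $1/q$ of them.

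Suppose that $N$ is an elementary abelian $\ell$-group. Commutators of lifts define a nondegenerate $G$-invariant alternating form $\langle\ ,\ \rangle$ on $N$. In particular, $\ell\neq\operatorname{char}k$. Let $L$ be the $\F_\ell$-span of a basis of a free summand of large rank. We choose linearly independent $x_1,\ldots,x_\rho\in L$, one at a time, with $\langle x_i,gx_{i'}\rangle=0$ for all $i,i'$ and all $g\in G$. At step $i$, we have to solve $|G|$ homogeneous quadratic equations on a subspace of $L$ of codimension at most $(|G|+1)(i-1)$. By the Chevalley--Warning theorem, we can reach a large $\rho$.

The $x_i$ generate a totally isotropic free submodule $A$ of rank $\rho$. The lifts of its elements span a commutative semisimple algebra, on which $N/A^\perp=\Hom(A,k^\ast)$ acts by the regular representation. So this group permutes the primitive idempotents simply transitively. An element $t\neq 1$ of $G$ fixes either none of them, or as many as it fixes elements of the free module $\Hom(A,k^\ast)$. This is a proportion at most $2^{-\rho}$.
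\end{proof}

\section{Lifting through abelian layers}\label{abelian}
We return to the setting of Section~\ref{setup}.

\subsection{Invariant generators of the augmentation ideal}
\begin{proposition}\label{generation}
Let $(\beta,\phi)$ be a structure of level $j$ which satisfies (\ref{supplement}), and let $p$ be a prime. Assume either that $j=1$, or that $T_{j-1}\not\cong\Z/p$ and $(\beta,\phi)$ lifts a $p$-framed structure of level $j-1$. Then $(\beta,\phi)$ is $p$-framed.
\end{proposition}

Write $Q:=Q_j$ and $W:=W_j$. Let $N:=W_1$ if $j=1$, and $N:=\ker(Q\to Q_{j-1})$ otherwise. We call a simple $Q$-module \emph{new} if both $N$ and $W$ act nontrivially on it. We need a bound for the cohomology of such modules.

\begin{lemma}\label{hone}
Let $M$ be a new simple $\bar\F_pQ$-module. Either $\dim H^1(Q,M)\leq(\dim M)/d$, or the $|G|$ conjugates of $M$ are pairwise nonisomorphic.
\end{lemma}

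\begin{proof}
Since $M^N=0$, the group $H^1(Q,M)$ embeds in $H^1(N,M)^Q$. If $N$ is abelian, its order is prime to $p$ and this vanishes. Otherwise, $N=\prod_xS_x$ with $S_x$ simple. Let $M_x$ be the sum of the simple $N$-submodules of $M$ on which $S_x$, and no other factor, acts nontrivially. By the K\"unneth formula, $H^1(N,M)=\bigoplus_xH^1(S_x,M_x)$. We can assume that this is nonzero. Then $M$ is the direct sum of the $M_x$ over a single $Q$-orbit of indices.

If $j=1$, that orbit consists of one factor of $W_1$, and the second alternative holds. Let $j>1$. If $W$ moves $x$, the orbit has length at least $d$, and (S1) gives
\[\dim H^1(Q,M)\leq\dim H^1(S_x,M_x)\leq\dim M_x\leq(\dim M)/d.\]

If $W$ fixes $x$, it acts on $S_x$ through a normal subgroup of $\operatorname{Inn}(S_x)$. If this were the whole group, $W$ would contain $S_x$ and have a simple quotient nontrivial on $N\cap W$, against Lemma~\ref{simplequot}. So $W$ centralizes $S_x$. Then $H^1(S_x,M_x)$, like $M_x$, has no trivial $W$-constituent, and $H^1(Q,M)=0$.
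\end{proof}

\begin{proof}[Proof of Proposition~\ref{generation}]
For $j=1$, start with $\zeta_i=0$. For $j>1$, start with lifts $\zeta_i\in J$ of the elements given at level $j-1$. Let $U$ be the largest semisimple quotient of $I_p(Q)$. By Nakayama's lemma, we must arrange that the $\xi_i$ generate each isotypic component of $U$.

Recall that $\Hom_Q(I_p(Q),M)=Z^1(Q,M)$. Neither $N$ nor $W$ maps onto $\Z/p$. So, if one of them acts trivially on $M$, the $M$-component of $U$ is the same for $Q$ as for the corresponding quotient of $Q$. It is generated by the $\xi_i$, by the hypothesis on level $j-1$ or by (\ref{supplement}).

Since $J$ acts nontrivially on every new module, the image of $J\,I_p(Q)\subseteq J$ in $U$ contains all the new components. We can thus alter the images of the $\zeta_i$ in these components at will, leaving the others unchanged.

Fix a $G$-orbit of new modules. Let $\Lambda$ be the product of the corresponding simple quotients of $\F_pQ$, and $U_\Lambda$ the corresponding part of $U$. We claim that
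\begin{itemize}
\item[$(\ast)$] the projective cover of the $\Lambda\rtimes G$-module $U_\Lambda$ is a direct summand of $\Lambda^n$.
\end{itemize}
Granting this, let $a\colon\Lambda^n\to U_\Lambda$ be the equivariant map which sends the standard basis to the $\xi_i$. Redefining $a$ on that summand, we get a surjection $a'$ such that $a'-a$ factors through a projective module. Hence $a'-a=\sum_gg\sigma g^{-1}$ for a $\Lambda$-linear map $\sigma$. The standard basis is fixed by $G$, so $a'$ sends it to elements of the form $\xi_i+\Tr u_i$, as required.

By the Noether--Deuring theorem, we can prove $(\ast)$ over $\bar\F_p$, again one $G$-orbit at a time. Let $\delta$ be the dimension of the simple modules $M$ in the orbit and $h:=\dim H^1(Q,M)$. Each $M$ has multiplicity $\delta$ in $\Lambda$ and multiplicity $\dim Z^1(Q,M)=\delta+h\leq n\delta$ in $U_\Lambda$. If $G$ permutes these modules freely, then $\Lambda\rtimes G$ is semisimple, and $(\ast)$ follows.

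Otherwise, $h\leq\epsilon\delta$ with $\epsilon=1/(4|G|)$, by Lemma~\ref{hone} and (D2). Let $e\in\Lambda$ be the image of the idempotent of Proposition~\ref{rokhlin}, and put $f:=\Tr e$. The direct summand $\Lambda f=\bigoplus_g\Lambda g(e)$ of $\Lambda$ is induced from $\Lambda e$, and is therefore projective. The inclusion of the augmentation ideal in the group algebra induces an equivariant surjection $U_\Lambda\to\Lambda$. Hence $U_\Lambda\cong\Lambda f\oplus U'$, where every $M$ has multiplicity at most $2\epsilon\delta$ in $U'$.

Some $M$ has multiplicity at least $(1-\epsilon)\delta/|G|\geq 2\epsilon\delta$ in $\Lambda e$. Thus $\Lambda e$ maps onto the $M$-component of $U'$, and the induced module $\Lambda f$ maps onto $U'$. The projective summand $(\Lambda f)^2$ of $\Lambda^n$ then maps onto $U_\Lambda$, which proves $(\ast)$.
\end{proof}

\subsection{An equivariant Magnus embedding}
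\begin{proposition}\label{ablift}
If $T_j\cong\Z/p$, every framed structure of level $j$ lifts to a framed structure of level $j+1$.
\end{proposition}

\begin{proof}
Write $Q:=Q_j$, and let $\xi_i$, $\zeta_i$ be as in (\ref{xi}) for the prime $p$. Put $P:=(\F_pQ)^n$, with standard basis $b_1,\ldots,b_n$, and let $\partial\colon P\to I_p(Q)$ send $b_i$ to $\xi_i$. Consider the $G$-group
\[Q':=\{(v,q)\in P\rtimes Q\mid\partial v=q-1\}.\]
If the $\xi_i$ are replaced by the elements $x_i-1$, where the $x_i$ are the images of a basis of $F$, the same formula is the Magnus description of $F/M_p(K_j)$, with $M_p:=M_{\Z/p}$ (cf.\ \cite{Gru}). By the Krull--Schmidt theorem and the uniqueness of projective covers, two surjections $P\to I_p(Q)$ differ by an automorphism of $P$. We can therefore identify $Q'$ with $Q_{j+1}$ over $Q$. This lifts the action.

Since $W_j$ is perfect, $J=J^2$, and so $\partial(JP)=J$. Choose $z_i\in JP$ with $\partial z_i=\zeta_i$, and let $\rho$ be the equivariant endomorphism $b_i\mapsto b_i-\Tr z_i$ of $P$. Then $\partial\rho(b_i)=\phi(\eta_i)$. Hence
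\[\phi'(f):=\bigl(\rho(\phi(Df)),\,\phi(f)\bigr)\]
is an equivariant homomorphism $F\to Q'$ lifting $\phi$.

The derivation $(v,q)\mapsto v$ induces an equivariant surjection $\pi\colon I_p(Q')\to P$, with $\pi(\phi'(\eta_i))=\rho(b_i)$. Its kernel is $I_p(R)I_p(Q')$, where $R:=\ker(Q'\to Q)$, since the quotient of $I_p(Q')$ by this submodule is, like $P$, an extension of $I_p(Q)$ by $R$. As $R$ is a normal $p$-subgroup, this kernel lies in the radical of $I_p(Q')$.

The ideal $J'$ of level $j+1$ maps onto $J$, so $\pi(J')\supseteq JP$. Choose $\zeta_i'\in J'$ with $\pi(\zeta_i')=z_i$. Then $\pi(\phi'(\eta_i)+\Tr\zeta'_i)=b_i$. By Nakayama's lemma, the lifted structure is $p$-framed. In particular, it satisfies (\ref{supplement}), and Proposition~\ref{generation} takes care of the other primes.
\end{proof}

\section{A congruence for generating tuples}\label{counting}
Let $S$ be a nonabelian finite simple group, identified with $\operatorname{Inn}(S)$. Let $O_1$ be a subgroup of $\Out(S)$, let $A$ be its preimage in $\Aut(S)$, and let $C$ be its centralizer in $\Out(S)$. For $r\geq 5$, we denote by $c(r)$ the number of generating $r$-tuples of $A$ lying over a given generating $r$-tuple of $O_1$.

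\begin{proposition}\label{congruence}
Let $p$ be a prime and $r\geq 21$. For all sufficiently divisible $t>0$, we have
\[v_p\bigl(c(r+t)-c(r)\bigr)\geq v_p(|S|\,|C|)+r-21.\]
\end{proposition}

What matters is that the constant $21$ does not depend on $S$. The proof requires a divisibility property of simultaneous conjugacy classes.

\begin{lemma}\label{orbits}
Let $X$ and $H$ be subgroups of a finite group, where $p$ divides $|X|$ and $H$ is a $p$-group normalizing $X$. Assume that every subgroup of $H/(H\cap X)$ is generated by five elements. Then, for $u\geq 16$, the number of orbits of $H$ on $X^u$ is divisible by $p^{u-16}$.
\end{lemma}

\begin{proof}
As $|C_X(H)|\equiv|X|\bmod p$, there is a subgroup $Z\leq X$ of order $p$ centralized by $H$. Project $X^u$ to $(X/Z)^{u-1}$ by means of the last $u-1$ coordinates. A fiber is the product of $X$ and a $Z^{u-1}$-torsor. Its stabilizer $H'$ acts on the torsor through a homomorphism $\lambda\colon H'\to Z^{u-1}$. The number of $H'$-orbits in the fiber is thus
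\[\frac{p^{u-1}}{|H'|}\sum_{g\in\ker\lambda}|X^g|.\]
So it suffices to prove the following claim, for every $H$ as in the statement. Put $H_0:=H\cap X$. Let $L\lhd H$ have elementary abelian quotient, and let $Y\subseteq X$ be an $H$-invariant set with $YH_0=Y$. Then
\begin{equation}\label{mass}
\frac1{|H|}\sum_{g\in L}|Y^g|\in p^{-15}\Z.
\end{equation}

The group $H$ permutes the cosets $xH_0\subseteq Y$. The expression (\ref{mass}) is the sum, over representatives of the orbits, of the analogous expressions for a coset and its stabilizer. By induction on $|H|$, we can assume that $Y=xH_0$.

Then $x^{-1}gx\in H_0g$ for all $g\in H$, so $x$ normalizes $H$ and $H_0$. If $g$ fixes a point of $Y$, then $x^{-1}gx$ is $H$-conjugate to $g$, and so is every $x^{-i}gx^i$. Hence (\ref{mass}) is unchanged if we replace $L$ by $\bigcap_ix^iLx^{-i}$. We can thus assume that $x$ normalizes $L$.

Put $N:=L\cap H_0$ and $E:=H_0/N$. The group $E$ is elementary abelian and commutes with $L/N$, and $L$ acts trivially on $Y/N$. All subgroups of $L/N$ are generated by five elements, and $[H:L]$ divides $p^5|E|$. The expression (\ref{mass}) equals $\dim(\C Y)^L/[H:L]$. It remains to show that $p^{10}\dim(\C Y)^L$ is divisible by $|E|$.

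For $\theta\in\Irr N$, let $e_\theta$ be the central idempotent, and let $E_\theta$ and $L_\theta$ be the stabilizers. By Schur's lemma, for $y$ in $Y$ or in $H_0$, the space $e_\theta\C[yN]^N$ is a line if $y$ fixes $\theta$, and zero otherwise. The group $L_\theta/N$ acts on this line by a character $\chi_y$. The cosets $yN\subseteq Y$ which fix $\theta$, if there are any, form a torsor under $E_\theta$. Multiplying the lines, we see that $a\mapsto\chi_a$ is a homomorphism on $E_\theta$ and that $\chi_{ya}=\chi_y\chi_a$. The image of this homomorphism has order at most $p^5$. Therefore
\[d_\theta:=\dim(e_\theta\C Y)^{L_\theta}\]
is zero or the order of its kernel, and $p^5d_\theta$ is divisible by $|E_\theta|$.

Finally, $\dim(\C Y)^L$ is the sum of the $d_\theta$ over the $L$-orbits in $\Irr N$. The group $E$ permutes these orbits and preserves $d_\theta$. If $E'$ is the stabilizer of the $L$-orbit of $\theta$, then $E'/E_\theta$ is an elementary abelian section of $L/N$, so it has order at most $p^5$. The contribution $[E:E']d_\theta$ of each $E$-orbit thus lies in $p^{-10}|E|\Z$.
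\end{proof}

\begin{proof}[Proof of Proposition~\ref{congruence}]
Put $u:=r-5$, and use a generating $r$-tuple of $O_1$ whose last $u$ entries are trivial. For a subgroup $J\leq A$ with $JS=A$, its lifts to $J$ form a set $\Omega_J\times(J\cap S)^u$, where $\Omega_J$ is the set of lifts of the first five entries.

Let $P$ be a Sylow $p$-subgroup of the preimage of $C$ in $\Aut(S)$, so that $v_p|P|=v_p(|S||C|)$. It acts by conjugation on the lifts, and freely on the set $\mathcal G$ of generating lifts. In the Burnside ring of $P$, we have
\[[\mathcal G]=\sum_{l\geq 0}(-1)^l\Bigl[\coprod_{J=J_0<\cdots<J_l=A}\Omega_J\times(J\cap S)^u\Bigr].\]
Indeed, for a tuple which does not generate $A$, the chains cancel equivariantly in pairs, by inserting or deleting at the bottom the subgroup which it generates.

For fixed $J$, let $\mu_J$ be the alternating sum of the sets of chains, a virtual $N_P(J)$-set. For $T\leq N_P(J)$, its number of $T$-fixed points is the M\"obius number of the lattice of $T$-invariant subgroups between $J$ and $A$.

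We claim that this number vanishes if $T_0:=T\cap S$ is not contained in $J$. The subgroup $JT_0$ belongs to the lattice and differs from $J$. By Weisner's theorem, it is enough to show that $J'T_0\neq A$ for every $J'\neq A$ in the lattice. If equality held, $J'$ would be a proper normal supplement to $S$ in the almost simple group $A$. It would then be trivial, and $A=T_0$ would be a $p$-group, which is absurd.

Consequently, $\mu_J$ is an integral combination of orbits $N_P(J)/T$ with $T\cap S\leq J$. Counting $P$-orbits, we find that $c(r)/|P|$ is an integral combination, with coefficients independent of $r$, of numbers
\[\#\bigl(X^u/H\bigr)=\frac1{|H|}\sum_{g\in H}|C_X(g)|^u,\]
where $X=J\cap S$, the group $H\leq P$ normalizes $X$, and $H\cap S\leq X$.

If $p\nmid|X|$, such a number changes by an arbitrarily high power of $p$ when we add to $u$ a sufficiently divisible $t$. If $p\mid|X|$, then $H/(H\cap X)$ embeds in $\Out(S)$. By (S2) and Lemma~\ref{orbits}, the numbers for $u$ and $u+t$ are both divisible by $p^{r-21}$.
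\end{proof}

\section{Lifting through nonabelian layers}\label{nonabelian}
\begin{proposition}\label{nonablift}
If $T_j$ is nonabelian, every framed structure $(\beta,\phi)$ of level $j$ lifts to a framed structure of level $j+1$.
\end{proposition}

In this section, we write $S:=T_j$, $O:=\Out(S)$, $Q:=Q_j$, $W:=W_j$ and $\bar Q:=Q/W$.

\subsection{Extensions by powers of a simple group}
For a group $\Delta$, a \emph{$\Delta$-bundle} is a finite $\Delta\times O$-set $X$ on which $O$ acts freely. Let $\tilde X$ be a free $\Aut(S)$-set with $\tilde X/S=X$, and put $m:=|X/O|$. The map from the $\Aut(S)$-equivariant permutations of $\tilde X$ to the $O$-equivariant permutations of $X$ is the projection $\Aut(S)\wr\Sym_m\to O\wr\Sym_m$. Pulling it back along the action of $\Delta$, we get an extension
\[1\to S^m\to\Delta_X\to\Delta\to 1.\]
Lifting a homomorphism $\Phi\to\Delta$ to $\Delta_X$ is the same as lifting the action of $\Phi$ from $X$ to $\tilde X$.

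Let $\gamma\colon\Phi\to\Delta$ be an epimorphism from a free profinite group of finite rank onto a finite group, with kernel $L$. Then $X(\gamma):=\Epi(L,S)/S$ is a $\Delta$-bundle. The action of $\Phi$ on $\Epi(L,S)$ induces an isomorphism $\Phi/M_S(L)\cong\Delta_{X(\gamma)}$. By Gasch\"utz's lemma, the isomorphism class of $X(\gamma)$ depends only on $\Delta$ and the rank of $\Phi$. In particular, it is invariant under automorphisms of $\Delta$.

Let $X_0$ be the $Q$-bundle of the projection $F\to Q$, so that $Q_{j+1}=Q_{X_0}$.

\begin{definition}
A $Q\rtimes G$-bundle $X$ is \emph{admissible} if the action of $F\rtimes G$ on $X$, through $\phi$, lifts to $\tilde X$.
\end{definition}

Disjoint unions of admissible bundles are admissible. By pullback, so is every bundle which maps to an admissible one.

Here is a supply of examples. For $s\geq n$, let $\Phi_s$ be the free profinite product of $F$ and the free profinite group on the $G$-set $G\times\{1,\ldots,s\}$. It is a $G$-group, free of rank $n+s|G|$, and $\phi$ extends to an equivariant epimorphism $\gamma_s\colon\Phi_s\to Q$. The group $\Phi_s\rtimes G$ acts on $\Epi(\ker\gamma_s,S)$. So $X_s:=X(\gamma_s)$ is an admissible bundle.

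Our aim is to make $X_0$ an admissible bundle.

\subsection{The points fixed by $W$}\label{fixed}
Let $\bar K$ be the kernel of the projection $F\to\bar Q$ and $\bar X$ the associated $\bar Q$-bundle. The class of an epimorphism $K_j\to S$ is fixed by $W$ if and only if the epimorphism extends to $\bar K$, and the extension is then unique. So $X_0^W$ is obtained from $\bar X$ by removing the classes which factor through $W=\bar K/K_j$.

By Lemma~\ref{simplequot}, there are no such classes unless $S\cong\Alt_d$. In that case, they extend to $F$, and so are fixed by $\bar Q$. Conversely, a class fixed by $\bar Q$ extends to $F$, and so is trivial on $K_j\leq M_{\Alt_d}(F)$. Hence $X_0^W$ is $\bar X$ if $S\not\cong\Alt_d$, and is the complement of the $\bar Q$-fixed points in $\bar X$ otherwise.

By (\ref{supplement}), $\phi$ induces an equivariant epimorphism $\bar\phi\colon F\to\bar Q$. We have $X(\bar\phi)\cong\bar X$. Thus $X_0^W$ is isomorphic to a $G$-invariant part $X'$ of $X(\bar\phi)$. The natural action of $F\rtimes G$ on $\Epi(\ker\bar\phi,S)$ shows that $X'$ is admissible. Moreover, the resulting homomorphism $F\to\bar Q_{X'}$ is surjective.

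\subsection{The remaining orbits}
Put $\cH_0:=Q\times O$ and $\cH:=(Q\rtimes G)\times O$. A subgroup $\Gamma\leq\cH_0$ with $\Gamma\cap O=1$ is the graph of a homomorphism $\psi_\Gamma\colon Q_\Gamma\to O$, where $Q_\Gamma\leq Q$. Since $W$ is perfect and $O$ is solvable, $Q_\Gamma$ contains $W$ only if $\Gamma$ does. Therefore
\begin{equation}\label{index}
W\not\leq\Gamma\quad\Longrightarrow\quad m_\Gamma:=[Q:Q_\Gamma]\geq d.
\end{equation}
Let $k(\Gamma)$ be the number of orbits in $X_0$ isomorphic to $\cH_0/\Gamma$. It depends only on the $\cH$-conjugacy class of $\Gamma$.

\begin{lemma}\label{many}
If $W\not\leq\Gamma$ and $k(\Gamma)\neq 0$, then $k(\Gamma)\geq|G|^2$.
\end{lemma}

\begin{proof}
Put $Y:=\cH_0/\Gamma$ and $m:=m_\Gamma$. Let $E\leq\Aut(S)\wr\Sym_m$ be the preimage of the image of $Q$ in $O\wr\Sym_m$. Its unique minimal normal subgroup is $N:=S^m$. By (S3), at least $|N|^n/2$ epimorphisms $F\to E$ lift the composition of the projections $F\to Q\to E/N$.

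Since $Y$ occurs in $X_0$, one of them is nontrivial on $K_j$. They all differ by automorphisms of $F$, and $K_j$ is characteristic, so they all map $K_j$ onto $N$. Each of them thus gives an $F\times\Aut(S)$-equivariant injection $\tilde Y\to\Epi(K_j,S)$, which determines it.

There are at most $k(\Gamma)|Y|$ embeddings of $Y$ in $X_0$, and each has $|N|$ lifts to $\tilde Y$. Since $|Y|=m|O|\leq m|S|$, we get $k(\Gamma)\geq|S|^{m-1}/(2m)$. We conclude by (\ref{index}) and (D3).
\end{proof}

Fix $\Gamma$ as in Lemma~\ref{many} and a prime $p$. Put
\[\cN:=N_{\cH}(\Gamma)/\Gamma,\qquad\cN_0:=N_{\cH_0}(\Gamma)/\Gamma,\qquad G_\Gamma:=\cN/\cN_0\leq G.\]
Let $P$ be a Sylow $p$-subgroup of $\cN$ and $P_0:=P\cap\cN_0$. For a $Q$-bundle $Y$, let $\nu(Y)$ be the number of points of $Y^\Gamma$ with trivial stabilizer in $P_0$.

\begin{lemma}\label{compare}
For $s$ sufficiently divisible, $v_p\bigl(\nu(X_s)-\nu(X_0)\bigr)\geq v_p(|P_0|\,|G|)$.
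\end{lemma}

\begin{proof}
For $B\leq P_0$, let $\Gamma_B$ be its preimage in $\cH_0$. By M\"obius inversion,
\[\nu(Y)=\sum_{B\leq P_0}\mu(B)\,|Y^{\Gamma_B}|,\]
where $\mu(B)=(-1)^bp^{b(b-1)/2}$ if $B$ is elementary abelian of order $p^b$, and $\mu(B)=0$ otherwise. Note that $|B|$ divides $p\,\mu(B)$.

Only the subgroups $B$ with $\Gamma_B\cap O=1$ contribute. Fix one, and write $\psi$ and $m$ for the homomorphism and the index attached to $\Gamma_B$. Since $\Gamma_B/\Gamma$ is a $p$-group and $W$ is perfect, $W\not\leq\Gamma_B$. So $m\geq d$. We use the notation of Section~\ref{counting}, with $O_1$ the image of $\psi$.

The preimage of $Q_{\Gamma_B}$ in $\Phi_s$ is free of rank $r+ms|G|$, where $r:=m(n-1)+1$. The class of an epimorphism $\ker\gamma_s\to S$ is fixed by $\Gamma_B$ if and only if it extends to an epimorphism of this preimage onto $A$ which lifts $\psi$. The extension is then unique. Conversely, such a lift either maps $\ker\gamma_s$ onto $S$ or factors through $Q_{\Gamma_B}$. The number of lifts of the second kind is independent of $s$. The same discussion applies to $X_0$, with rank $r$. Hence
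\[|X_s^{\Gamma_B}|-|X_0^{\Gamma_B}|=\frac{c(r+ms|G|)-c(r)}{|S|}.\]
By Proposition~\ref{congruence}, this has valuation at least $v_p|C|+r-21$.

The normalizer of $\Gamma_B$ in $\cH_0$ meets $O$ in $C$, so its order divides $|\Gamma_B|\,m\,|C|$. Thus $|N_{P_0}(B)|$ divides $|B|\,m\,|C|$. The total contribution of the $P_0$-conjugates of $B$ to $\nu(X_s)-\nu(X_0)$ therefore has valuation at least
\[v_p|P_0|+r-22-v_p(m)\geq v_p|P_0|+m-21-\log_2m.\]
We conclude by (D3).
\end{proof}

\begin{lemma}\label{extend}
There is an admissible bundle $X=X'\sqcup X''$, with $X'$ as in Section~\ref{fixed}, which is isomorphic to $X_0$ as a $Q$-bundle.
\end{lemma}

\begin{proof}
We start from $X'$. We treat the $\cH$-conjugacy classes of subgroups $\Gamma$ with $W\not\leq\Gamma$ and $k(\Gamma)\neq 0$ one at a time, by decreasing order of $\Gamma$. Let $Y$ be the admissible bundle built before the class of $\Gamma$ is reached.

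Call $\Sigma\leq\cH$ \emph{admissible} if $\Sigma\cap\cH_0=\Gamma$ and $\cH/\Sigma$ is an admissible bundle. The group $\Gamma$ is itself admissible. Indeed, by Gasch\"utz's lemma, $\gamma_s$ factors through an epimorphism onto $F$, so $X_0$ embeds in $X_s$ and $\cH/\Gamma$ maps to $X_s$.

For $\Sigma$ admissible, $\Sigma/\Gamma$ embeds in $G_\Gamma$. Let $i(\Sigma)$ be its index there. As a $Q$-bundle, $\cH/\Sigma$ consists of $i(\Sigma)$ orbits of each type $\cH$-conjugate to $\cH_0/\Gamma$. So we have to write $k(\Gamma)$ as a sum of numbers $i(\Sigma)$. These are at most $|G|$, and hence every multiple of their greatest common divisor $e$ which is at least $|G|^2$ is such a sum. By Lemma~\ref{many}, it suffices to prove that $v_p(k(\Gamma))\geq v_p(e)$ for each prime $p$.

Let $Z$ be any admissible bundle. The group $P$ permutes the points counted by $\nu(Z)$. The stabilizer of such a point meets $\cN_0$ trivially, so it is of the form $\Sigma/\Gamma$ with $\Sigma$ admissible. The length of its orbit has valuation $v_p|P_0|+v_p(i(\Sigma))$. It follows that
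\[v_p(\nu(Z))\geq v_p|P_0|+v_p(e).\]
This applies to $Z=Y$ and to $Z=X_s$. Since $e$ divides $|G|$, it also holds for $X_0$, by Lemma~\ref{compare}.

An orbit of $X_0$ not yet accounted for by $Y$ has stabilizers of order at most $|\Gamma|$. It has $\Gamma$-fixed points only if it is isomorphic to $\cH_0/\Gamma$, and they then form an $\cN_0$-torsor. Hence
\[\nu(X_0)=\nu(Y)+k(\Gamma)\,|\cN_0|.\]
As $P_0$ is a Sylow subgroup of $\cN_0$, we obtain $v_p(k(\Gamma))\geq v_p(e)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{nonablift}]
Take $X$ as in Lemma~\ref{extend}, and identify $Q_{j+1}$ with $Q_X$. Admissibility gives a lift $F\rtimes G\to(Q\rtimes G)_X$, which on $X'$ we choose as in Section~\ref{fixed}. Its restriction to $G$ defines, by conjugation, an action $\beta'$ on $Q_{j+1}$ lifting $\beta$. Its restriction to $F$ is an equivariant lift $\phi'$ of $\phi$.

The kernel of $Q_{j+1}\to\bar Q_{X'}$ is an extension of $W$ by the product of the simple factors indexed by $X''/O$. It maps onto $W_1$, so it contains $W_{j+1}$. Conversely, the normal subgroup $W_{j+1}$ maps onto $W$ and moves each of those factors, so it contains them. Hence $Q_{j+1}/W_{j+1}=\bar Q_{X'}$. Since $F$ maps onto this group, $(\beta',\phi')$ satisfies (\ref{supplement}). It is framed by Proposition~\ref{generation}.
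\end{proof}

\section{Closed subgroups of $\Out(\widehat F_n)$}\label{end}

\subsection{Passing to the limit}
\begin{proof}[Proof of Theorem~\ref{approx}]
By Proposition~\ref{generation}, the structure $(\beta_1,\phi_1)$ is framed. By Propositions~\ref{ablift} and~\ref{nonablift}, it extends to a compatible sequence of framed structures $(\beta_j,\phi_j)$. The $\beta_j$ define an action $\beta$ of $G$ on $F=\varprojlim Q_j$. It is framed, because the elements (\ref{xi}) are fixed by $G$.

Item (i) holds by the definition of $\beta_1$. Item (ii) holds with $K'=K_1$, because $G$ permutes freely the factors of $W_1$, which are normal in $Q_1$. Finally, $W_j$ is perfect, so (\ref{supplement}) shows that $\phi_j$ maps $F$ equivariantly onto the largest solvable quotient of $Q_j$. This gives (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $G=\varprojlim G_i$, with $G_i$ finite, $G_0=1$ and surjective transition maps. We construct framed actions $\alpha_i$ of $G_i$ on $F$, trivial on the maximal prosolvable quotient, and a decreasing sequence of open characteristic subgroups $L_i$ such that $\alpha_i$ embeds $G_i$ in $\Out(F/L_i)$.

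Start with the trivial action and $L_0=F$. Given $\alpha_i$, regard it as a framed action of $G_{i+1}$ and apply Theorem~\ref{approx} with $K=L_i$. This gives $\alpha_{i+1}$. We take $L_{i+1}\leq K'$, contained in all open subgroups of index at most $i+1$.

The actions of $G$ on the groups $F/L_i$ are compatible. So they define a continuous action on $F$, which is trivial on the maximal prosolvable quotient. An element of $G$ which acts by an inner automorphism has trivial image in every $G_i$, and is therefore trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(i) Apply Theorem~\ref{main} to a countably infinite power of the given finite group. Every open subgroup of this power contains a factor.

(ii) A countable residually finite group embeds in a countable product of finite groups. Conversely, subgroups of a profinite group are residually finite.

(iii) Use the action given by Theorem~\ref{main}. Since $F$ is torsion free, a finite normal subgroup of $F\rtimes G$ centralizes $F$ and embeds in $G$, so it is trivial. Suppose that $F\rtimes G$ is the completion of a finitely generated virtually free group $\Gamma$. Then $\Gamma\cap F$ is torsion free and has completion $F$, so it is free of rank $n$. Hence $G$ embeds in $\Out(F_n)$, and therefore in $\mathrm{GL}_n(\Z)$, by \cite{BT}.
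\end{proof}

\subsection{Some open questions}
The construction gives no control on whether the automorphisms obtained are limits of automorphisms of $F_n$.

\begin{question}
For $n\geq 3$, is the closure of $\Out(F_n)$ in $\Out(\widehat F_n)$ virtually torsion free?
\end{question}

The actions of Theorem~\ref{main} are trivial on the abelianization. At the other extreme, one can try to prescribe the action there.

\begin{question}
Which finite subgroups of $\mathrm{GL}_n(\widehat\Z)$ lift isomorphically to $\Out(\widehat F_n)$?
\end{question}

\begin{thebibliography}{99}
\bibitem{BT} G.~Baumslag, T.~Taylor. \emph{The centre of groups with one defining relator}. Math. Ann. \textbf{175} (1968), 315--319.
\bibitem{Belyi} G.~V.~Belyi. \emph{On Galois extensions of a maximal cyclotomic field}. Math. USSR Izv. \textbf{14} (1980), 247--256.
\bibitem{BFH} M.~Bestvina, M.~Feighn, M.~Handel. \emph{The Tits alternative for $\Out(F_n)$, I and II}. Ann. of Math. \textbf{151} (2000), 517--623, and \textbf{161} (2005), 1--59.
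\bibitem{BCL} F.~M.~Bleher, T.~Chinburg, A.~Lubotzky. \emph{On representations of $\mathrm{Gal}(\overline{\Q}/\Q)$, $\widehat{GT}$ and $\Aut(\hat F_2)$}. arXiv:2004.08860.
\bibitem{BV} M.~R.~Bridson, K.~Vogtmann. \emph{Automorphism groups of free groups, surface groups and free abelian groups}. arXiv:math/0507612.
\bibitem{BW} M.~R.~Bridson, R.~D.~Wade. \emph{Actions of higher-rank lattices on free groups}. Compos. Math. \textbf{147} (2011), 1573--1580.
\bibitem{Culler} M.~Culler. \emph{Finite groups of outer automorphisms of a free group}. Contemp. Math. \textbf{33} (1984), 197--207.
\bibitem{DL} E.~Detomi, A.~Lucchini. \emph{Probabilistic generation of finite groups with a unique minimal normal subgroup}. J. London Math. Soc. \textbf{87} (2013), 689--706.
\bibitem{Gas} W.~Gasch\"utz. \emph{Zu einem von B.~H. und H.~Neumann gestellten Problem}. Math. Nachr. \textbf{14} (1955), 249--252.
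\bibitem{GLS} D.~Gorenstein, R.~Lyons, R.~Solomon. \emph{The classification of the finite simple groups, Number 3}. Amer. Math. Soc. (1998).
\bibitem{Gru} K.~W.~Gruenberg. \emph{Relation modules of finite groups}. CBMS Regional Conf. Ser. in Math. \textbf{25}, Amer. Math. Soc. (1976).
\bibitem{Hall} P.~Hall. \emph{The Eulerian functions of a group}. Quart. J. Math. \textbf{7} (1936), 134--151.
\bibitem{HZ} W.~Herfort, P.~Zalesskii. \emph{Virtually free pro-$p$ groups}. Publ. Math. IH\'ES \textbf{118} (2013), 193--211.
\bibitem{KT} C.~Kratzer, J.~Th\'evenaz. \emph{Fonction de M\"obius d'un groupe fini et anneau de Burnside}. Comment. Math. Helv. \textbf{59} (1984), 425--438.
\bibitem{Lub} A.~Lubotzky. \emph{Combinatorial group theory for pro-$p$-groups}. J. Pure Appl. Algebra \textbf{25} (1982), 311--325.
\bibitem{LM} A.~Lucchini, F.~Menegazzo. \emph{Generators for finite groups with a unique minimal normal subgroup}. Rend. Sem. Mat. Univ. Padova \textbf{98} (1997), 173--191.
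\bibitem{RZ} L.~Ribes, P.~Zalesskii. \emph{Profinite groups}. Second edition, Springer (2010).
\bibitem{Zim} B.~Zimmermann. \emph{\"Uber Hom\"oomorphismen $n$-dimensionaler Henkelk\"orper und endliche Erweiterungen von Schottky-Gruppen}. Comment. Math. Helv. \textbf{56} (1981), 474--486.
\end{thebibliography}
\end{document}
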